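# The connected components of surface group character varieties of simple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple real Lie group with finite centre. We prove that, apart from the Cayley components, the connected components of the $G$-character variety of a closed surface of genus $g\ge2$ are determined by the topological type of the flat bundle. We also classify higher Teichmüller spaces: a component consists of discrete and faithful representations if and only if it consists of $\Theta$-positive or of maximal representations. This proves the conjectures of Bradlow, Collier, García-Prada, Gothen and Oliveira, and shows that the list of higher Teichmüller spaces predicted by Guichard and Wienhard is complete.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge 2$, with fundamental group $\pi=\langle a_i,b_i\mid\prod[a_i,b_i]\rangle$. Let $G$ be a connected noncompact Lie group with simple Lie algebra and finite centre. The character variety $\mathcal X(G)$ is the space of conjugacy classes of reductive representations $\pi\to G$. It has the same components as $\mathrm{Hom}(\pi,G)$.

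Lifting the images of the generators to the universal cover $\tilde G$ and evaluating the relation gives the topological type $c(\rho)\in\pi_1(G)$. Write $\mathcal X_c(G)$ for the locus of type $c$. If $G$ is Hermitian of real rank $r$, then $c$ determines the Toledo invariant $\tau(c)$. The Milnor–Wood inequality says that $|\tau(c(\rho))|\le r(g-1)$, and $\rho$ is *maximal* when equality holds.

### Previous results

The space $\mathcal X_c$ is connected for compact and for complex groups [Ra, Li]. Goldman [Go] counted the components for the covers of $\mathrm{PSL}_2(\mathbb R)$.

Further components occur for split groups [Hi2], for Hermitian groups of tube type [BGG2, BGR], for $\mathrm{SO}(p,q)$ [ABCGGO], and for the quaternionic forms of $F_4,E_6,E_7,E_8$. Bradlow, Collier, García-Prada, Gothen and Oliveira [BCGGO] constructed all of these from *magical* $\mathfrak{sl}_2$-triples and called them *Cayley components*. They consist of representations that are $\Theta$-positive in the sense of Guichard and Wienhard [GW, GLW].

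The introduction of [BCGGO] conjectures that there are no other exotic components, and no higher Teichmüller spaces other than the Cayley and maximal ones. This had been verified, one family at a time, for groups of type $\mathrm{SL}_n(\mathbb R)$, $\mathrm{SU}(p,q)$, $\mathrm{SU}^*(2n)$, $\mathrm{Sp}(p,q)$, $\mathrm{SO}(2,3)$ and $\mathrm{SO}(p,q)$ with $p,q\ne2$. The cases listed there as open are $\mathrm{Sp}(2n,\mathbb R)$ for $n>2$, $\mathrm{SO}^*(2n)$, $\mathrm{SO}(2,n)$ for $n>3$, and all exceptional real forms. See [Br] for a survey.

The case of $\mathrm{SU}(p,q)$ rests on the holomorphic triples of Bradlow and García-Prada [BG]. It was settled by varying their stability parameter [BGG1, BGGH].

### New results

**Theorem A.** *For every $c\in\pi_1(G)$, the space $\mathcal X_c(G)$ has at most one component that is not a Cayley component. More precisely:*

1. *If $G$ is not Hermitian, there is exactly one such component, and it contains a representation into a compact subgroup.*
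2. *If $G$ is Hermitian and $|\tau(c)|<r(g-1)$, then $\mathcal X_c(G)$ is nonempty and connected.*
3. *If $G$ is Hermitian of non-tube type and $|\tau(c)|=r(g-1)$, then $\mathcal X_c(G)$ is nonempty and connected.*

The remaining components are the maximal ones in tube type, and these are known to be Cayley.

**Theorem B.** *For a component $\mathcal C$ of $\mathcal X(G)$ the following are equivalent.*

1. *Every representation in $\mathcal C$ is discrete and faithful.*
2. *No representation in $\mathcal C$ sends $a_1$ into a compact subgroup.*
3. *$\mathcal C$ is a Cayley component or consists of maximal representations.*

*Moreover, a representation is $\Theta$-positive for some $\Theta$ if and only if it lies in a Cayley component.*

Theorem B and the first assertion of Theorem A also hold for the possibly disconnected group of real points of a connected complex simple group (§7). Together they give all four conjectures of [BCGGO].

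**Corollary C.** *The number of components of $\mathcal X(G)$ is*

- $6\cdot2^{2g}+2n(g-1)-1$ *for* $\mathrm{Sp}(2n,\mathbb R)$, $n\ge3$;
- $4\lfloor n/2\rfloor(g-1)+1$ *for* $\mathrm{SO}^*(2n)$, $n\ge3$;
- $2^{2g+2}+8g-10$ *for* $\mathrm{SO}_0(2,n)$, $n\ge4$.

*For the connected centreless exceptional groups the numbers are as follows.*

| $G$ | non-Cayley | Cayley | $G$ | non-Cayley | Cayley |
|---|---|---|---|---|---|
| $G_{2(2)}$ | 2 | 1 | $E_{6(-26)}$ | 1 | 0 |
| $F_{4(4)}$ | 2 | 3 | $E_{7(7)}$ | 4 | 2 |
| $F_{4(-20)}$ | 1 | 0 | $E_{7(-5)}$ | 4 | 2 |
| $E_{6(6)}$ | 2 | 1 | $E_{7(-25)}$ | $12g-13$ | 2 |
| $E_{6(2)}$ | 6 | 3 | $E_{8(8)}$ | 2 | 1 |
| $E_{6(-14)}$ | $12g-11$ | 0 | $E_{8(-24)}$ | 2 | 1 |

### Method

Following Hitchin, we minimise the energy on each component. There are four steps.

- In §3 we show that the criterion for a *smooth* local minimum [Hi2, BGG1] holds at a suitable minimum of every component, singular or not, provided the grading is allowed to be real.
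- In §4 we classify the gradings that satisfy this criterion. They are Hermitian or magical.
- In §5 we prove connectedness for the analogue of holomorphic triples in every Hermitian group, without wall-crossing.
- In §6 we realise each non-maximal type by a representation with an elliptic generator.

The convexity argument in §3 is akin to the balancedness condition of Kim and Pansu [KP]. Prehomogeneous spaces were applied to Hodge bundles in [BCGT]. The half-integer case of §4 is related to Hsiao's odd magical triples [Hs].

## 2. Background

Let $K\subset G$ be a maximal compact subgroup and $H=K^{\mathbb C}$. Let $\mathfrak g=\mathfrak h\oplus\mathfrak m$ be the complexified Cartan decomposition, with involution $\theta$ and Killing form $B$. The only nonzero $\theta$-stable ideal of $\mathfrak g$ is $\mathfrak g$ itself.

### 2.1 Higgs bundles

Fix a Riemann surface structure $X$ on $\Sigma$, with canonical bundle $K_X$. A *Higgs bundle* $(E,\varphi)$ is a holomorphic $H$-bundle $E$ with a section $\varphi\in H^0(E(\mathfrak m)\otimes K_X)$. Its deformation complex is
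$$\mathcal D:\quad E(\mathfrak h)\xrightarrow{\ \mathrm{ad}\,\varphi\ }E(\mathfrak m)\otimes K_X .$$
We use the following standard facts; see [Hi1, Hi2, Si1, Si2, GGM1, Sch] and [ABCGGO, §§2–3].

**(H1)** The moduli space $\mathcal M$ of polystable Higgs bundles is homeomorphic to $\mathcal X(G)$. Semistability is Zariski open in families, and a family of semistable Higgs bundles maps continuously to $\mathcal M$. If $(E,\varphi)$ is semistable, every $\mathrm{ad}\,\varphi$-invariant subbundle of $E(\mathfrak g)$ has degree $\le0$.

**(H2)** The energy $\mathcal E=\|\varphi\|_{L^2}^2$, computed in the harmonic metric, is continuous and proper on each component of $\mathcal M$. Up to a constant factor it is the energy of the equivariant harmonic map. The function $s\mapsto\mathcal E(E,s\varphi)$, $s>0$, has nonnegative derivative. If the derivative vanishes at $s=1$, there is a holomorphic Hermitian, hence parallel, section $\zeta$ of $E(\mathfrak h)$ with $[\zeta,\varphi]=\varphi$. In that case the point is fixed by scaling.

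**(H3)** For polystable $(E,\varphi)$ put $\mathfrak z=\{y\in H^0(E(\mathfrak g)):[y,\varphi]=0\}$. This is the complexified Lie algebra of the centraliser of the corresponding representation. It consists of parallel sections and is stable under $\theta$ and under taking adjoints. The group $\mathrm{Aut}(E,\varphi)$ is reductive, with Lie algebra $\mathfrak z\cap H^0(E(\mathfrak h))$. The space $\mathbb H^2(\mathcal D)$ is dual to $\mathfrak z\cap H^0(E(\mathfrak m))$.

**(H4)** Let $x=(E,\varphi)$ be polystable, and let $v\in\mathbb H^1(\mathcal D)$ be a small harmonic form. The Kuranishi series $\beta(v)=v+\beta_2(v)+\cdots$ is built from $v$ using brackets and the Hodge-theoretic operators of $\mathcal D$. It defines a Higgs bundle $x_v$ when the harmonic part $o(v)\in\mathbb H^2(\mathcal D)$ of $[\beta(v),\beta(v)]$ vanishes. The map $v\mapsto x_v$ identifies the germ of $o^{-1}(0)/\!\!/\mathrm{Aut}(x)$ at $0$ with the germ of $\mathcal M$ at $x$. In particular, $x_v\ne x$ in $\mathcal M$ unless $v$ lies in the null cone of $\mathrm{Aut}(x)$.

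By (H1), Riemann–Roch and Serre duality we have:

**Lemma 2.1.** *Let $(E,\varphi)$ be semistable, and let $N\subset E(\mathfrak g)$ be a nonzero subbundle killed by $\mathrm{ad}\,\varphi$. Then $H^1(N)\neq0$ and $H^0(N^*\otimes K_X)\ne0$.*

For any two-term complex of bundles on $X$ there is an exact sequence
$$0\to H^1(\ker)\to\mathbb H^1\to H^0(\mathrm{coker})\to0, \tag{1}$$
and $\mathbb H^2=H^1(\mathrm{coker})$.

### 2.2 Cayley components

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $e,f\in\mathfrak m$ and $h\in\mathfrak h$. It is *magical* for our real form if its centraliser lies in $\mathfrak h$ and all highest weight vectors of positive weight lie in $\mathfrak m$. Such a triple is even.

Pass to the adjoint group, and let $C$ be the centraliser of the triple. Let $K_X^\times$ be the frame bundle of $K_X$. A Higgs bundle has *Slodowy form* if:

- $E$ is induced from $E_C\times_XK_X^\times$ by $(c,t)\mapsto c\,t^{-h/2}$, for some $C$-bundle $E_C$; and
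- $\varphi=e+\psi$, where $\psi$ takes values in $\mathfrak m\cap\ker\mathrm{ad}f$.

**(C1)** [BCGGO] For a magical triple, the polystable Higgs bundles of Slodowy form are a union of components, called the Cayley components. This union is homeomorphic to the moduli space of polystable data $(E_C,\psi)$. For general $G$, a component is Cayley if its adjoint image lies in a Cayley component. Hermitian groups of non-tube type have no Cayley components. In tube type, the Cayley components are exactly the maximal ones.

**(C2)** Representations in Cayley components are $\Theta$-positive. The $\Theta$-positive representations are discrete and faithful and form a union of components [GLW, BGLPW]. Maximal representations are discrete and faithful [BIW]. Hermitian groups of non-tube type have no positive structure [GW].

### 2.3 Hermitian groups

The facts in this subsection are classical; see [Lo]. The group $G$ is Hermitian when $\mathfrak h$ has nonzero centre. The centre is then a line, acting by opposite characters on the summands of $\mathfrak m=\mathfrak m^+\oplus\mathfrak m^-$. The $H$-orbits in $\mathfrak m^+$ are the sets of elements of rank $0,1,\dots,r$. Let $\Omega$ be the open orbit.

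The preimage of $K$ in $\tilde G$ is $\tilde K=\mathbb R\times K_1$, with $K_1$ compact and simply connected.

Let $e_1,\dots,e_r\in\mathfrak m^+$ be normalised root vectors for strongly orthogonal long roots. All sums $e=\sum e_j$ of this kind lie in a single $K$-orbit $\check S\subset\Omega$. Every permutation of the $e_j$ is induced by an element of $K$.

Each $e\in\check S$ determines a homomorphism $\iota_e:\widetilde{\mathrm{SL}}_2(\mathbb R)\to\tilde G$. Its image commutes with the stabiliser $S$ of $e$ in $\tilde K$. The complexified Lie algebra of $S$ is a Levi factor of the stabiliser of $e$ in $\mathfrak h$.

Let $R(u)\in\widetilde{\mathrm{SL}}_2(\mathbb R)$ be the rotation of the hyperbolic plane through $2\pi u$, so that $R(1)$ generates the centre. Then
$$\mathrm{Ad}(\iota_eR(u))\,e=\exp(2\pi iu)\,e .$$
The Toledo invariant is the restriction to $\pi_1(G)$ of the homomorphism $\tau:\tilde K\to\mathbb R$ with kernel $K_1$ and $\tau(\iota_eR(u))=ru/2$. Put $S_1=S\cap K_1$.

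| real form | $r$ | $K_1$ | $\mathfrak m^+$ | $S_1$ | tube type |
|---|---|---|---|---|---|
| $\mathfrak{su}(p,q)$, $p\le q$ | $p$ | $\mathrm{SU}_p\times \mathrm{SU}_q$ | $p\times q$ matrices | $\mathrm{SU}_p\times \mathrm{SU}_{q-p}$ | iff $p=q$ |
| $\mathfrak{sp}(2n,\mathbb R)$ | $n$ | $\mathrm{SU}_n$ | $\mathrm{Sym}^2\mathbb C^n$ | $\mathrm{SO}_n$ | yes |
| $\mathfrak{so}^*(2n)$ | $\lfloor n/2\rfloor$ | $\mathrm{SU}_n$ | $\Lambda^2\mathbb C^n$ | $\mathrm{Sp}(r)$ | iff $n$ even |
| $\mathfrak{so}(2,n)$, $n\ge5$ | 2 | $\mathrm{Spin}_n$ | $\mathbb C^n$ | $\mathrm{Spin}_{n-1}$ | yes |
| $\mathfrak e_{6(-14)}$ | 2 | $\mathrm{Spin}_{10}$ | $\mathbb C^{16}$ | $\mathrm{Spin}_7$ | no |
| $\mathfrak e_{7(-25)}$ | 3 | $E_6$ | $\mathbb C^{27}$ | $F_4$ | yes |

In non-tube type, $\mathfrak m^+\setminus\Omega$ has complex codimension at least $2$.

In tube type, $\Omega=\{\Delta\ne0\}$ for a relative invariant $\Delta$ of degree $r$. Let $Z$ be the orbit of rank $r-1$.

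- The complement of $\Omega\cup Z$ is empty or has codimension at least $2$.
- The map $\Delta:\Omega\cup Z\to\mathbb C$ is a submersion. Each fibre is one orbit of the connected group $H'=[H,H]$.
- The fibre $F=\Delta^{-1}(1)$ is homotopy equivalent to $K_1/S_1$, so it is simply connected.

## 3. A good minimum in every component

Given a parallel Hermitian section $\zeta$ of $E(\mathfrak h)$, a subscript $k\in\mathbb R$ denotes the $k$-eigenspace of $\mathrm{ad}\,\zeta$.

**Proposition 3.1.** *Every component of $\mathcal M$ contains a polystable $(E,\varphi)$, with a parallel Hermitian section $\zeta$ of $E(\mathfrak h)$, such that:*

1. *$\mathfrak z$ is abelian and consists of semisimple elements;*
2. *$[\zeta,\varphi]=\varphi$;*
3. *for every real $k>0$, the map $\mathrm{ad}\,\varphi:E(\mathfrak h)_k\to E(\mathfrak m)_{k+1}\otimes K_X$ is an isomorphism.*

*Proof.* Among the points minimising $\mathcal E$ on the component, choose $x=(E,\varphi)$ with $\dim\mathfrak z$ least. Let $\rho$ be the corresponding representation.

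**Step 1: $\mathfrak z$ is abelian.** Let $\mathfrak z_{\mathbb R}=\mathfrak z_{\mathfrak k}\oplus\mathfrak z_{\mathfrak p}$ be the Cartan decomposition of the centraliser of $\rho$. Take $y\in\mathfrak z_{\mathfrak k}$ and a surjection $n:\pi\to\mathbb Z$, and put
$$\rho_t(\gamma)=\rho(\gamma)\exp(t\,n(\gamma)\,y).$$
By (H3), $\exp(ty)$ fixes the image of the harmonic map pointwise. The same harmonic map is therefore $\rho_t$-equivariant. So $\rho_t$ is reductive and also minimises the energy.

The representation $\rho_t$ preserves the splitting $\mathfrak z_{\mathbb R}\oplus\mathfrak z_{\mathbb R}^\perp$. For small $t\neq0$ it has no invariants in the second summand, by semicontinuity. Its invariants in the first summand form the kernel of $\mathrm{ad}\,y$. Minimality of $\dim\mathfrak z$ thus gives $[\mathfrak z_{\mathfrak k},\mathfrak z_{\mathbb R}]=0$.

It follows that $[\mathfrak z_{\mathfrak p},\mathfrak z_{\mathfrak p}]\subset\mathfrak z_{\mathfrak k}$ is $B$-orthogonal to $\mathfrak z_{\mathfrak k}$, so it is zero. Hence $\mathfrak z$ is abelian. Its elements commute with their adjoints and so are semisimple. This proves assertion 1.

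**Step 2: choice of the grading.** By (H2) there is a $\zeta$ satisfying assertion 2. It normalises $\mathfrak z$. Eigenvectors of $\mathrm{ad}\,\zeta$ with nonzero eigenvalue are nilpotent, so $[\zeta,\mathfrak z]=0$.

The complex $\mathcal D$ is the orthogonal sum of the complexes
$$\mathcal D_k:\quad E(\mathfrak h)_k\to E(\mathfrak m)_{k+1}\otimes K_X .$$
Call $k$ the *weight*. Weights add under the bracket in (H4). By (H3), the space $\mathbb H^2(\mathcal D)$ is concentrated in weight $-1$.

The identity component $T$ of $\mathrm{Aut}(x)$ is a torus. Let $\mathfrak a$ be the space of Hermitian elements of its Lie algebra. Everything said so far remains true if $\zeta$ is replaced by $\zeta+\eta$ with $\eta\in\mathfrak a$.

Let $(k_i,\lambda_i)\in\mathbb R\times\mathfrak a^*$ be the joint weights on $\mathbb H^1(\mathcal D)$. The largest weight for the grading by $\zeta+\eta$ is
$$\mu(\eta)=\max_i\,\bigl(k_i+\lambda_i(\eta)\bigr).$$
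We claim that $\mu(\eta)\le0$ for some $\eta$.

Suppose not. Then the convex piecewise linear function $\mu$ attains a minimum $\kappa>0$. After changing $\zeta$ we may assume that it does so at $\eta=0$. Then $0$ lies in the convex hull of $\{\lambda_i:k_i=\kappa\}$, since otherwise $\mu$ would decrease in some direction.

Choose a small nonzero vector in each joint weight space with $k_i=\kappa$, and let $v$ be their sum. It has weight $\kappa$. By the Hilbert–Mumford criterion it is not in the null cone of $T$, which is also the null cone of $\mathrm{Aut}(x)$.

The term $\beta_n(v)$ has weight $n\kappa$. So the obstruction $o(v)$ has only positive weights, and it vanishes. By (H4) we obtain a point $x_v\neq x$ in the same component.

For $s\ge1$, the gauge transformation $s^{-\zeta}$ identifies the rescaled Higgs bundle $s\cdot x_v$ with $x_{s^{-\kappa}v}$. Hence $s\cdot x_v\to x$ as $s\to\infty$. The function $\mathcal E(s\cdot x_v)$ is nondecreasing, is at least $\mathcal E(x)$, and tends to $\mathcal E(x)$. So it is constant. By (H2), $x_v$ is fixed by scaling, and therefore $x_v=x$. This contradiction proves the claim.

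We may thus choose $\zeta$ so that $\mathbb H^1(\mathcal D_k)=0$ for all $k>0$.

**Step 3.** Fix $k>0$. By the sequence (1) and Lemma 2.1, the kernel of $\mathcal D_k$ is zero. By (1) again, its cokernel has no sections, so it is torsion free. The cokernel is therefore $N^*\otimes K_X$, where $N$ is the kernel of the transposed map
$$\mathrm{ad}\,\varphi:E(\mathfrak m)_{-k-1}\to E(\mathfrak h)_{-k}\otimes K_X .$$
Lemma 2.1 forces $N=0$. This proves assertion 3. ∎

## 4. Classification of the minima

**Proposition 4.1.** *For $(E,\varphi)$ as in Proposition 3.1, one of the following holds:*

- (a) *$\varphi=0$;*
- (b) *$G$ is Hermitian, and $\varphi\ne0$ takes values in $\mathfrak m^+$ or takes values in $\mathfrak m^-$;*
- (c) *$(E,\varphi)$ has Slodowy form for a magical triple, and so lies in a Cayley component.*

We pass to the adjoint group and assume $\varphi\ne0$. Regard $\zeta$ as an element of $\mathfrak h$. Then $E$ reduces to a bundle $E_0$ for the reductive group $H_0=Z_H(\zeta)$, and $\mathfrak m_1\neq0$. At every point of $X$, the field $\varphi$ takes its value in
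$$\mathcal U=\{e\in\mathfrak m_1:\ \mathrm{ad}\,e:\mathfrak h_k\to\mathfrak m_{k+1}\text{ is bijective for all }k>0\}.$$
This set is the nonvanishing locus of a product of determinants, so it is an affine $H_0$-variety.

The algebra $\bigoplus_{k\in\mathbb Z}(\mathfrak h_{2k}\oplus\mathfrak m_{2k+1})$ is reductive and $\mathbb Z$-graded. By [Vi], $H_0$ has finitely many orbits in $\mathfrak m_1$, and every nonzero $e\in\mathfrak m_1$ lies in a triple $(e,h,f)$ with $h\in\mathfrak h_0$ and $f\in\mathfrak m_{-1}$.

Choose $e\in\mathcal U$ whose orbit is **closed** in $\mathcal U$. By Matsushima's criterion, its stabiliser in $H_0$ is reductive.

**Lemma 4.2.** *Either $G$ is Hermitian and $\mathfrak m_1$ is contained in $\mathfrak m^+$ or in $\mathfrak m^-$, or $e\ne0$ and $(e,h,f)$ is magical.*

*Proof.* If $e=0$, then $\mathfrak h_k=0$ for all $k>0$, and by duality for all $k\ne0$. So $\zeta$ is a nonzero central element of $\mathfrak h$, and the first alternative holds.

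Assume $e\ne0$. Let $\mathfrak c$ be the centraliser of the triple and put $\xi=\zeta-h/2\in\mathfrak c$. The element $\xi$ is semisimple with real eigenvalues.

A *string* is a $\theta$-stable irreducible $\mathfrak{sl}_2$-submodule of $\mathfrak g$ on which $\xi$ acts by a scalar $a$. The algebra $\mathfrak g$ is a direct sum of strings. A string of spin $j$ has dimension $2j+1$. Its weight vectors have $\zeta$-degrees $a-j,\dots,a+j$ and lie alternately in $\mathfrak h$ and $\mathfrak m$. We call the highest one the *top* and the lowest one the *bottom*.

**Step 1: the possible strings.** There are three rules.

- If the bottom is in $\mathfrak m$, then $a-j\le1$. This is the surjectivity in the definition of $\mathcal U$.
- If the top is in $\mathfrak h$, then $a+j\le0$, by injectivity. If also $j>0$, then $a+j<0$. Indeed, the tops of positive spin in $\mathfrak h_0$ span an ideal of nilpotent elements in the Lie algebra of the reductive stabiliser of $e$, so they vanish.
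- By the Killing form, the dual of a string is again a string. In the dual, $a$ is replaced by $-a$, and the $\theta$-signs of the top and bottom are exchanged.

If $j$ is an integer, the top and bottom have the same sign. Otherwise they have opposite signs. Applying the rules to a string and to its dual leaves only these possibilities:

| spin | top in | constraint |
|---|---|---|
| $j=0$ | $\mathfrak h$ | $a=0$ |
| $j=0$ | $\mathfrak m$ | $-1\le a\le1$ |
| $j\in\mathbb Z_{>0}$ | $\mathfrak m$ | $-j-1\le a\le j+1$ |
| $j\notin\mathbb Z$ | $\mathfrak m$ | $a>j$ |
| $j\notin\mathbb Z$ | $\mathfrak h$ | $a<-j$ |

Let $\mathfrak l$ be the sum of the strings of integer spin. Let $\mathfrak n^+$ and $\mathfrak n^-$ be the sums of the strings in the fourth and fifth rows respectively.

**Step 2: the second row does not occur.** Let $y$ span such a string, and let $w$ be the top of a string of spin $j>0$. If $[y,w]\ne0$, it is a top of the same spin and the opposite sign, and its value of $a$ differs from that of $w$ by at most $1$. The table forbids this.

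So $y$ commutes with all strings of positive spin. These generate a subalgebra normalised by $\mathfrak c$. It is therefore a nonzero $\theta$-stable ideal, hence all of $\mathfrak g$. Thus $y=0$.

We conclude that $\mathfrak c\subset\mathfrak h$ and that $\xi$ is central in $\mathfrak c$. If $\mathfrak n^\pm=0$, the triple is magical. From now on assume $\mathfrak n^\pm\ne0$.

**Step 3: $\mathfrak g=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+$ is a grading.** Take two strings in $\mathfrak n^+$, of spins $j_1$ and $j_2$. A string in their bracket has integer spin $j\le j_1+j_2$, and it satisfies $j_1+j_2<a\le j+1$. So $j=j_1+j_2$, and its top is the bracket of the two tops. That bracket lies in $\mathfrak h$, which the table forbids. Hence $[\mathfrak n^+,\mathfrak n^+]=0$. In the same way $[\mathfrak n^-,\mathfrak n^-]=0$.

The spaces $\mathfrak n^\pm$ are isotropic and dual to each other under $B$. We have $[\mathfrak l,\mathfrak n^\pm]\subset\mathfrak n^+\oplus\mathfrak n^-$ and
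$$B([\mathfrak l,\mathfrak n^\pm],\mathfrak n^\pm)=B(\mathfrak l,[\mathfrak n^\pm,\mathfrak n^\pm])=0 .$$
So $[\mathfrak l,\mathfrak n^\pm]\subset\mathfrak n^\pm$. Let $\delta\in\mathfrak g$ be the element that acts by $0$ on $\mathfrak l$ and by $\pm1$ on $\mathfrak n^\pm$. It is a central element of $\mathfrak c$.

**Step 4: every string in $\mathfrak n^\pm$ has spin $1/2$.** Choose a compact conjugation $\sigma$ of $\mathfrak g$ that preserves $\langle e,h,f\rangle$ and satisfies $\sigma\delta=-\delta$. It exists because the image of $\mathrm{SU}_2$ and the circle $\exp(i\mathbb R\delta)$ commute, and so lie in a common maximal compact subgroup.

Let $M^+\subset\mathfrak n^+$ be a string of spin $j$, and put $M^-=\sigma M^+\subset\mathfrak n^-$. The top of $M^-$ lies in $\mathfrak h$. Identify both modules with the abstract module $M$ of spin $j$, writing $u\mapsto u^\pm$. Let $\omega$ be the invariant symplectic form on $M$.

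Consider the equivariant map $M\otimes M\to\mathfrak l$ given by $u\otimes v\mapsto[u^+,v^-]$. The summands of $\Lambda^2M$ have spin $2j-n$ with $n$ odd. The top of such a summand maps to a vector of $\theta$-sign $(-1)^{n+1}=+1$. By the table, its image vanishes unless the spin is $0$. Therefore
$$[u^+,v^-]-[v^+,u^-]=\omega(u,v)\,y ,$$
where $y$ is the image of a nonzero invariant tensor.

For an orthonormal basis $w_i$ of $M^+$, the element $y$ is thus a nonzero multiple of $y_0=\sum[w_i,\sigma w_i]$. We have $\sigma y_0=-y_0$ and $B(\delta,y_0)=\sum B(w_i,\sigma w_i)\ne0$. Hence $B(y_0,y_0)>0$.

Since $\mathfrak n^+$ is abelian, $[[u^+,v^-],w^+]$ is symmetric in $u$ and $w$. Summing cyclically gives
$$\omega(u,v)[y,w^+]+\omega(v,w)[y,u^+]+\omega(w,u)[y,v^+]=0 .$$
Suppose $\dim M\ge4$. For any $w$ we can choose $u,v$ that are $\omega$-orthogonal to $w$ and satisfy $\omega(u,v)=1$. So $[y_0,M^+]=0$. Then $B(y_0,y_0)=\sum B([y_0,w_i],\sigma w_i)=0$, a contradiction. Thus $j=1/2$.

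**Step 5: conclusion.** The ideal $\mathfrak n^-\oplus[\mathfrak n^+,\mathfrak n^-]\oplus\mathfrak n^+$ is $\theta$-stable, so $\mathfrak l=[\mathfrak n^+,\mathfrak n^-]$. Hence $\mathfrak l$ contains only the spins $0$ and $1$.

By the table, $(h+\delta)/2$ acts by $0$ on $\mathfrak h$ and by $\pm1$ on $\mathfrak m$. So $G$ is Hermitian. Call the $+1$-eigenspace $\mathfrak m^+$. It is spanned by tops of positive spin and contains $e$. So $[\mathfrak h,e]=\mathfrak m^+$, and $e\in\Omega$.

The stabiliser of $e$ in $\mathfrak h$ has Levi factor $\mathfrak c$. Its nilpotent radical is spanned by the tops in $\mathfrak n^-$, so it is nonzero. Thus $\Omega$ is not affine, and $G$ is not of tube type.

By §2.3, the group $S_1$ is then semisimple and has codimension at most $1$ in $S$. So the centre of $\mathfrak c$ is $\mathbb C\delta$. It follows that $\xi=a\delta$ with $a>1/2$. The element $\zeta=h/2+a\delta$ has only negative eigenvalues on $\mathfrak m^-$, and therefore $\mathfrak m_1\subset\mathfrak m^+$. ∎

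*Proof of Proposition 4.1.* The first alternative of Lemma 4.2 gives (b). Suppose that the triple is magical.

Let $\Gamma=H_0\times\mathbb C^*$ act on $\mathcal U$, with the second factor acting by scalars. It has the same orbits as $H_0$.

If $\gamma\in H_0$ fixes $e$, then $\gamma h-h$ lies in $\mathfrak h\cap\ker\mathrm{ad}\,e\cap\mathrm{im}\,\mathrm{ad}\,e$, which is zero. So $\gamma$ centralises the triple. Consequently
$$\Gamma_e=\{(c\,t^{-h/2},\,t):\ c\in C\cap H_0,\ t\in\mathbb C^*\}.$$

Put $V=\mathfrak m_1\cap\ker\mathrm{ad}f$. It is $\Gamma_e$-stable, and $\mathfrak m_1=[\mathfrak h_0,e]\oplus V$. It is spanned by bottoms with $a=j+1>0$. So the group $\exp(\mathbb R\xi)\subset\Gamma_e$ contracts $e+V$ to $e$. Since $\mathcal U$ is open and invariant, $e+V\subset\mathcal U$.

Consider the map of smooth affine $\Gamma$-varieties
$$\Gamma\times_{\Gamma_e}(e+V)\longrightarrow\mathcal U .$$
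It is étale at $[1,e]$, and it maps the closed orbit of that point bijectively onto a closed orbit. By Luna's fundamental lemma [Lu], on saturated neighbourhoods of these orbits it is the base change of an étale map between the quotients. Both quotients are points: the first by the contraction, the second because $\mathcal U$ has a dense orbit. So the map is an isomorphism.

The Higgs field is a $\Gamma$-equivariant map $E_0\times_XK_X^\times\to\mathcal U$. The preimage of $e+V$ is therefore a reduction of structure group to $\Gamma_e$. In this reduction $\varphi=e+\psi$, with $\psi$ taking values in $V$. This is Slodowy form. ∎

**Remark 4.3.** If $\mathfrak c$ has zero centre, then $\xi=0$. In that case $V=0$ and $\psi=0$.

## 5. Connectedness in the Hermitian case

Let $G$ be Hermitian. A *pair* is a Higgs bundle with $\varphi\in H^0(E(\mathfrak m^+)\otimes K_X)$. For $\mathrm{SU}(p,q)$, pairs are holomorphic triples in the sense of [BG], with stability parameter $\sigma=2g-2$.

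Pairs form an algebraic stack, locally of finite type. Their deformation complex is
$$\mathcal D^+:\quad E(\mathfrak h)\to E(\mathfrak m^+)\otimes K_X,$$
and the stack is smooth wherever $\mathbb H^2(\mathcal D^+)=0$.

In non-tube type, call a pair *transverse* if $\varphi$ takes all its values in $\Omega$. In tube type, call it transverse if $\Delta(\varphi)$ is not identically zero and has only simple zeros.

Let $\mathcal Y_c$ be the open substack of transverse pairs of type $c$. It is smooth, because there the cokernel of $\mathcal D^+$ is a torsion sheaf.

We fix signs so that a polystable pair with $\varphi\ne0$ has $\tau<0$. In tube type the number of zeros of $\Delta(\varphi)$ is then
$$\nu=2\bigl(\tau(c)+r(g-1)\bigr).$$

**Lemma 5.1.** *If the Higgs bundle of Proposition 3.1 is a pair, then its component contains the image of a semistable transverse pair.*

*Proof.* The space $\mathbb H^2(\mathcal D^+)$ is dual to $\mathfrak z\cap H^0(E(\mathfrak m^-))$. Elements of the latter are both semisimple and nilpotent, so it is zero.

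Among all semistable pairs that map to the component and have $\mathbb H^2(\mathcal D^+)=0$, choose one for which the map $\mathcal D^+$ has the largest generic rank.

Suppose that its cokernel $Q$ is not torsion. Then $Q/\mathrm{torsion}=N^*\otimes K_X$, where $N\ne0$ is the kernel of $\mathrm{ad}\,\varphi$ on $E(\mathfrak m^-)$. By Lemma 2.1 this bundle has a nonzero section. The section lifts to $H^0(Q)$, and by (1) it lifts further to $\mathbb H^1(\mathcal D^+)$. By smoothness, the lift is tangent to a family $(E_t,\varphi_t)$.

At a general point $p\in X$, the derivative of $\varphi_t(p)$ is not tangent to the orbit of $\varphi(p)$. So $\varphi_t(p)$ lies in a different orbit for small $t\ne0$. There are finitely many orbits, so this orbit contains $\varphi(p)$ in its closure and has larger dimension. Semistability and the vanishing of $\mathbb H^2$ are open conditions, so this contradicts our choice.

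Thus $\varphi$ takes values in $\Omega$ outside a finite set. Near a point of this set, trivialise $E$ and $K_X$ over a small disc with coordinate $z$. On an annulus around the point, the surjection $\mathfrak h\to\mathfrak m^+$, $y\mapsto[y,\varphi(z)]$, splits holomorphically. By the implicit function theorem, for small $v\in\mathfrak m^+$ we can write
$$\varphi(z)+v=\gamma_v(z)\cdot\varphi(z)$$
on the annulus, with $\gamma_v(z)\in H$ holomorphic in $(v,z)$ and $\gamma_0=1$.

Reglue $E$ by $\gamma_v$, and use the field $\varphi+v$ on the disc. By Sard's theorem, for almost every $v$ the map $z\mapsto\varphi(z)+v$ is transverse to every orbit. In particular it misses the orbits of codimension at least $2$. Doing this at each point of the finite set gives a small, hence semistable, deformation that is transverse. ∎

**Proposition 5.2.** *Suppose that $G$ is of non-tube type, or that $\nu>0$. Then $\mathcal Y_c$ is irreducible if it is nonempty. Consequently its semistable locus maps into a single component of $\mathcal M$.*

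*Proof.* Since $\mathcal Y_c$ is smooth, it suffices to show that it is connected. Fix the $C^\infty$ bundle $E$. By completeness of Kuranishi families, a smooth path of transverse pairs $(\bar\partial_t,\varphi_t)$ on $E$ stays in one connected component of $\mathcal Y_c$. We join any two transverse pairs by such paths.

**Step 1: reduction to smooth sections.** Call a $C^\infty$ section $\varphi$ of $E(\mathfrak m^+)\otimes K_X$ *admissible* if:

- in non-tube type, it takes values in $\Omega$;
- in tube type, near each of its zeros $\Delta(\varphi)$ is a holomorphic coordinate times a smooth nowhere vanishing section.

In tube type an admissible section takes values in $\Omega\cup Z$.

The $\bar\partial$-operators on $E$ that make $\varphi$ holomorphic correspond to the solutions $\alpha\in\Omega^{0,1}(E(\mathfrak h))$ of the affine equation $[\alpha,\varphi]=-\bar\partial\varphi$. For admissible $\varphi$ there are local solutions, as follows.

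- Where $\varphi\in\Omega$, the map $\mathfrak h\to\mathfrak m^+$ is onto.
- Near a zero of $\Delta(\varphi)$, the form $\bar\partial\Delta(\varphi)$ is a smooth multiple of $\Delta(\varphi)$. A correction with values in the centre of $\mathfrak h$ therefore arranges that $\bar\partial\varphi\in\ker d\Delta$. The Lie algebra of $H'$ maps onto $\ker d\Delta$ at every point of $\Omega\cup Z$, which removes the remaining term.

A partition of unity gives global solutions. The same construction works with parameters for the paths built below, and at each endpoint the set of solutions is convex. So it suffices to join two admissible sections $\varphi_0,\varphi_1$ through admissible sections.

In non-tube type, a generic homotopy does this. Indeed $X\times[0,1]$ has real dimension $3$, while the complement of $\Omega$ has real codimension at least $4$. From now on assume tube type.

**Step 2: arranging $\Delta(\varphi_0)=\Delta(\varphi_1)$.** Take an isotopy of $X$ that is holomorphic near the zeros of $\Delta(\varphi_0)$, and lift it to the smooth bundles $E$ and $K_X$. It moves $\varphi_0$ through admissible sections. So we may assume that $\Delta(\varphi_0)$ and $\Delta(\varphi_1)$ have the same zeros $p_1,\dots,p_\nu$. Their ratio is then a smooth function $u:X\to\mathbb C^*$.

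Now drag $p_1$ around a loop $\gamma$ that avoids the other zeros. This is where we use $\nu>0$. The winding number of $u$ along a closed curve changes by the signed number of times that $p_1$ crosses the curve. So the class $[u]\in H^1(X,\mathbb Z)$ changes by the Poincaré dual of $\pm\gamma$.

We can therefore arrange $[u]=0$, and write $u=\exp(rw)$. Multiplying one of the sections by $\exp(tw)$, for $0\le t\le1$, makes the two values of $\Delta$ equal. Call the common value $s$.

**Step 3: the obstruction.** Both $\varphi_0$ and $\varphi_1$ are now sections of the submersion $W\to X$ with fibres
$$W_p=\{v\in\Omega\cup Z:\ \Delta(v)=s(p)\}.$$
Every smooth section of $W$ is admissible, and continuous homotopies of sections can be smoothed. It remains to show that $\varphi_0$ and $\varphi_1$ are homotopic as sections of $W$.

The connected group $H'$ is transitive on $Z$. Using gauge transformations supported near the $p_i$, we may assume $\varphi_0(p_i)=\varphi_1(p_i)$. By the local normal form of a submersion, we may further assume that the two sections agree on small closed discs $D_i$ around the $p_i$.

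Let $X^\circ$ be the complement of the interiors of these discs. Over $X^\circ$, the space $W$ is a fibre bundle with simply connected fibre $F$. The only obstruction to a homotopy relative to the boundary is the difference class
$$d(\varphi_0,\varphi_1)\in H^2(X^\circ,\partial X^\circ;\pi_2F)\cong(\pi_2F)_{\pi_1X^\circ}.$$
This group of coinvariants is a quotient of $A=(\pi_2F)_{\pi_1\partial D_1}$.

Let $\ell$ be a loop of sections over $D_1$, based at $\varphi_0$. Its restriction to $\partial D_1$ has a class $[\ell]\in H^1(\partial D_1;\pi_2F)\cong A$. Extend $\ell$ over a collar to a homotopy of $\varphi_0$. The resulting section still agrees with $\varphi_1$ on the discs, and the difference class has changed by the image of $\pm[\ell]$. So it suffices to show that every element of $A$ is of the form $[\ell]$.

**Step 4: removing the obstruction.** Choose trivialisations in which $s=z$ on $D_1$. Then $W|_{\partial D_1}$ is the preimage of a circle under $\Delta$, and it is homotopy equivalent to $\Omega$. The Hurewicz theorem and the Wang sequence give $A\cong H_2(\Omega)$. Under this isomorphism, $[\ell]$ is the class of the torus swept out by $\ell$ over $\partial D_1$.

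This torus bounds the solid torus swept out over $D_1$, which meets $Z$ transversally along the loop $\ell(p_1)$. So $[\ell]$ is the image of that loop under
$$H_1(Z)\cong H_3(\Omega\cup Z,\Omega)\longrightarrow H_2(\Omega).$$
This map is onto. Indeed, $\Omega\cup Z$ is the complement of a subvariety of complex codimension at least $2$ in a vector space, so $H_2(\Omega\cup Z)=0$.

Finally, every loop in $Z$ based at $\varphi_0(p_1)$ occurs as $\ell(p_1)$. Lift it to a path $\gamma_t$ in $H'$ starting at $1$, and consider the path of sections $\gamma_t\varphi_0$. Its two ends agree at $p_1$. They are therefore homotopic over a smaller disc, keeping the value at $p_1$ fixed. They are then homotopic over all of $D_1$, because $W$ is a fibre bundle over the remaining annulus. This closes the path to the required loop. ∎

## 6. Representations with an elliptic generator

**Proposition 6.1.** *Let $G$ be Hermitian and $c\in\pi_1(G)$.*

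1. *If $|\tau(c)|<r(g-1)$, there is a representation $\rho$ of type $c$ with $\rho(a_1)\in K$.*
2. *If $|\tau(c)|=r(g-1)$ and $G$ is of non-tube type, there is a representation of type $c$.*

*Proof.* By Gotô's theorem, every element of a compact connected semisimple group is a commutator. This settles the case $\tau(c)=0$, where $c\in K_1$.

It also shows that **every element of $S_1$ is a commutator in $S$**. The only case in which $S_1$ is not semisimple is $\mathfrak{sp}(4,\mathbb R)$. There $S_1=\mathrm{SO}_2$, and an element of $S$ acts on it by inversion, so the claim holds in that case too.

Exchanging $\mathfrak m^+$ and $\mathfrak m^-$ if necessary, assume $\tau(c)>0$. Put $s=2\tau(c)/r$, so that $0<s\le 2g-2$.

Suppose first that $s=2g-2$. Then $c=\iota_e(R(2g-2))\,k$, where $k$ fixes $e$ and $\tau(k)=0$. So $k\in S_1$. A Fuchsian representation expresses $R(2g-2)$ as a product of $g$ commutators. Apply $\iota_e$, and multiply one pair of generators by elements of $S$ whose commutator is $k$. This proves assertion 2.

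Now let $0<s<2g-2$, and put $u=(2g-2-s)/2>0$.

**Step 1: a relation in $\widetilde{\mathrm{SL}}_2(\mathbb R)$.** A closed surface of genus $g-1$ carries a hyperbolic metric with two cone points of angle $2\pi u$. This follows from [Tr], because $(4-2g)+2(u-1)=-s<0$.

The developing map gives a homomorphism to $\widetilde{\mathrm{SL}}_2(\mathbb R)$ from the fundamental group of the unit tangent bundle of the punctured surface. It sends the fibre to $R(1)$. It sends the tangent lift of a small circle around a cone point to a conjugate of $R(u)$.

The punctured surface has Euler characteristic $2-2g$. So the product of the two circles and of $g-1$ commutators is the $(2g-2)$-th power of the fibre. Since $R(u)R(2g-2)^{-1}=R(u+s)^{-1}$, we obtain
$$R(u)\,B_1R(u+s)^{-1}B_1^{-1}\prod_{i=2}^g[A_i,B_i]=1 \tag{2}$$
for suitable $A_i,B_i\in\widetilde{\mathrm{SL}}_2(\mathbb R)$.

**Step 2: two eigenvectors.** We claim that there are $a\in\tilde K$ and $e,e'\in\check S$ with
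$$\mathrm{Ad}(a)e=\exp(2\pi iu)\,e,\qquad \mathrm{Ad}(a)e'=\exp(2\pi i(u+s))\,e' .$$
The centre of $\tilde K$ acts on $\mathfrak m^+$ by all unit scalars. So only the ratio $\lambda=\exp(2\pi is)$ of the two eigenvalues matters.

In tube type, $\Delta(\mathrm{Ad}(k)v)=\exp(4\pi i\tau(k))\Delta(v)$ for $k\in\tilde K$. Taking $k=c$ gives $\lambda^r=1$. Let $a$ send $e_j$ to $e_{j-1}$, with indices modulo $r$. Take $e=\sum e_j$ and $e'=\sum\lambda^je_j$.

In non-tube type, it suffices to find a one-parameter subgroup of $\tilde K$ for which two elements of $\check S$ are weight vectors of different weights. There are three cases.

- For $p\times q$ matrices with $p<q$, give the matrix unit $E_{jk}$ the weight $k-j$. Take $\sum_{j\le p}E_{jj}$ and $\sum_{j\le p}E_{j,j+1}$.
- For $\Lambda^2\mathbb C^{2r+1}$, give $v_j\wedge v_k$ the weight $j+k$. Take $\sum_{j\le r}v_j\wedge v_{2r+1-j}$ and $\sum_{j\le r}v_j\wedge v_{2r+2-j}$.
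- For the half-spin module $\mathbb C^{16}$, two weights $\frac12(\pm1,\dots,\pm1)$ give strongly orthogonal roots when they differ in four places. Use the first coordinate as the weight. Take $v_{+++++}+v_{+----}$ and $v_{-+++-}+v_{----+}$.

**Step 3: the representation.** Write $\iota=\iota_e$, and choose $w\in\tilde K$ with $\mathrm{Ad}(w)e'=e$. By Step 2,
$$a=\iota(R(u))\,k,\qquad c\,waw^{-1}=\iota(R(u+s))\,k',\qquad\text{with } k,k'\in S .$$
Since $\tau(c)=rs/2$, we have $\tau(k)=\tau(k')$. So $kk'^{-1}\in S_1$, and there are $p,q\in S$ with $[p,q]=(kk'^{-1})^{-1}$. Define
$$\tilde a_1=a,\qquad\tilde b_1=\iota(B_1)\,w,\qquad\tilde a_2=\iota(A_2)\,p,\qquad\tilde b_2=\iota(B_2)\,q,$$
and put $\tilde a_i=\iota(A_i)$ and $\tilde b_i=\iota(B_i)$ for $i>2$.

The group $S$ commutes with the image of $\iota$, and $c$ is central. Hence
$$[\tilde a_1,\tilde b_1]=c\,kk'^{-1}\,\iota\bigl(R(u)B_1R(u+s)^{-1}B_1^{-1}\bigr).$$
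By (2), $\prod[\tilde a_i,\tilde b_i]=c$. Projecting to $G$ gives the required representation. ∎

## 7. Proofs of the main results

### Proof of Theorem A

Let $\mathcal C\subset\mathcal X_c(G)$ be a non-Cayley component. By Propositions 3.1 and 4.1, it contains a point of type (a) or (b).

If $G$ is not Hermitian, only (a) is possible. If $G$ is Hermitian, integrating the central part of Hitchin's equation shows that $\tau(c)$ is a positive multiple of $\|\varphi^-\|^2-\|\varphi^+\|^2$, where $\varphi^\pm$ are the components of $\varphi$ in $\mathfrak m^\pm$. So in all cases $c$ determines whether $\varphi$ is zero, takes values in $\mathfrak m^+$, or takes values in $\mathfrak m^-$.

In case (a) we use the classical argument. Two polystable holomorphic structures on the same smooth bundle are joined by a complex line of $\bar\partial$-operators. The semistable locus of this line is Zariski open, hence connected. So $\mathcal C$ is unique.

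In case (b), we may assume by symmetry that $\varphi$ takes values in $\mathfrak m^+$. By Lemma 5.1, $\mathcal C$ meets the image of the semistable locus of $\mathcal Y_c$. In tube type we have $\nu>0$, because maximal components are Cayley. Proposition 5.2 now shows that $\mathcal C$ is unique.

It remains to prove existence. If $G$ is not Hermitian, then $K$ is semisimple. By Gotô's theorem each $c$ is realised by a representation into $K$. By (C2), this representation is not in a Cayley component.

If $G$ is Hermitian, Proposition 6.1 gives a representation of type $c$ in cases 2 and 3. Its semisimplification has the same type. By (C1) there are no Cayley components in these cases, so $\mathcal X_c(G)$ is connected. ∎

### Proof of Theorem B

The implication 3 ⇒ 1 is (C2). The implication 1 ⇒ 2 holds because $a_1$ has infinite order.

For 2 ⇒ 3, suppose that $\mathcal C$ is neither Cayley nor maximal. If $G$ is not Hermitian, then $\mathcal C$ contains a representation into $K$. If $G$ is Hermitian, then $\mathcal C=\mathcal X_c(G)$ by Theorem A. So $\mathcal C$ contains the semisimplification of the representation in Proposition 6.1(1). The conjugacy class of an element of $K$ is closed, so the semisimplification still sends $a_1$ into a conjugate of $K$. In both cases condition 2 fails.

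Finally, let $\rho$ be $\Theta$-positive. By (C2) its component satisfies condition 1, and $G$ is not Hermitian of non-tube type. By condition 3 and (C1), the component is Cayley. The converse is part of (C2). ∎

### Disconnected real forms

Let $G$ be the group of real points of a connected complex simple group $G_{\mathbb C}$. Sections 3 and 4 did not use connectedness of $G$. Consider two non-Cayley components whose flat $G$-bundles are topologically isomorphic.

If the bundles reduce to $G^0$, the representations take values in $G^0$. After conjugation by an element of $G$ they have the same type in $\pi_1(G^0)$. The connected case then applies.

Otherwise case (b) of Proposition 4.1 cannot occur. In that case $H_0$ would preserve $\mathfrak m^+$. It would then lie in the centraliser in $G_{\mathbb C}$ of the centre of $\mathfrak h$, which is the connected group $H^0$. So both components contain points with $\varphi=0$, and they coincide by the argument for case (a). They also contain representations into $K$.

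This proves Theorem B and the first assertion of Theorem A for $G$.

### Proof of Corollary C

For the three classical families, the topological types are as follows.

| $G$ | $\pi_1(G)$ | image of $\tau$ | components for each sign of maximal $\tau$ |
|---|---|---|---|
| $\mathrm{Sp}(2n,\mathbb R)$ | $\mathbb Z$ | $\mathbb Z$ | $3\cdot2^{2g}$, by [GGM2] |
| $\mathrm{SO}^*(2n)$ | $\mathbb Z$ | $\frac12\mathbb Z$ | $1$, by [BGG3] |
| $\mathrm{SO}_0(2,n)$ | $\mathbb Z\times\mathbb Z/2$ | $\mathbb Z$ | $2^{2g+1}$, by [BGG2] |

Theorem A adds one component for each non-maximal type, which gives the stated numbers.

Now let $G$ be exceptional and centreless. If $G$ is not Hermitian, the number of non-Cayley components is $|\pi_1(G)|$. For $E_{6(-14)}$ and $E_{7(-25)}$, the map $\tau$ identifies $\pi_1(G)$ with $\frac13\mathbb Z$ and $\frac12\mathbb Z$ respectively. This gives the non-Cayley columns.

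Most entries in the Cayley columns were known [Hi2, BCGGO]. All of them can be obtained as follows. The magical triples, and their centralisers $C$ in the adjoint group, are [BCGGO, CM]:

- the principal triple of each split form, with $C=1$;
- one triple for each quaternionic form of $F_4,E_6,E_7,E_8$, with $C=\mathrm{SO}_3,\ \mathrm{PGL}_3,\ \mathrm{PSp}_6,\ F_4$ respectively;
- the tube-type triple of $E_{7(-25)}$, with $C=F_4$.

In each case $\mathfrak c$ has zero centre. By Remark 4.3, every Cayley component contains a semistable Higgs bundle of Slodowy form with $\psi=0$. For a minimum of type (b) in $E_{7(-25)}$, the same conclusion follows from Lemma 5.1 with $\nu=0$.

For a fixed triple and a fixed topological type of $E_C$, these Higgs bundles form a nonempty connected family. By (C1), different types of $E_C$ give different components. So each $H$-conjugacy class of triples contributes $|\pi_1(C)|$ components.

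In $F_{4(4)}$ the two kinds of triple contribute different components, because Higgs fields in the Hitchin component are everywhere regular. Each kind of triple forms a single $H$-conjugacy class, except in $E_{7(7)}$ and $E_{7(-25)}$. In these two cases $G$ has index $2$ in the real points of the adjoint group, and there are two classes. They give the two Hitchin components of $E_{7(7)}$ and the two signs of $\tau$ for $E_{7(-25)}$. ∎
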